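# Uniqueness of self-similar profiles with a prescribed number of nodes for the harmonic map, Yang–Mills and semilinear heat flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** An equivariant self-similar singularity of the harmonic map heat flow into a sphere has a profile that solves a second order ODE. We classify these profiles in every dimension $d\ge3$ and every degree of equivariance. Up to reflection, at most one of them crosses the equator exactly $k$ times. We determine when it exists, and we show that it is nondegenerate, with exactly $k-1$ unstable equivariant modes besides the shift of the blow-up time. The same holds for the Yang–Mills flow. The method also gives uniqueness, for each number of nodes, of equivariant harmonic maps between spheres, and of rapidly decaying solutions of the Haraux–Weissler equation for $\frac n{n-2}<p<\frac{n+2}{n-2}$.

## 1. Introduction

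Supercritical geometric flows, such as the harmonic map heat flow
$$\partial_\tau U=\Delta U+|\nabla U|^2U,\qquad U(\cdot,\tau):\mathbb R^d\to\mathbb S^m,\qquad d\ge3,$$
can develop singularities by shrinking self-similarly. Let $\Omega:\mathbb S^{d-1}\to\mathbb S^{m-1}$ be a map whose components are spherical harmonics of degree $\ell\ge1$, and put $\mu=\ell(\ell+d-2)$. The *corotational* case is $\Omega=\mathrm{id}$, $\ell=1$. The map
$$U=\big(\sin\phi(r)\,\Omega(x/|x|),\ \cos\phi(r)\big),\qquad r=|x|/\sqrt{-\tau},$$
solves the flow for $\tau<0$ when
$$\phi_{rr}+\Big(\frac{d-1}r-\frac r2\Big)\phi_r-\frac{\mu}{2r^2}\sin2\phi=0.\tag{1.1}$$

A *shrinker* is a nonzero bounded solution of (1.1) on $(0,\infty)$ with $\phi=O(r^\ell)$ at $0$, which is the behavior required by smoothness of $U$. Its *nodes* are the radii at which $U$ meets the equator, that is, $\cos\phi=0$. Equivariant perturbations of a shrinker are governed by the operator
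$$\mathcal L=\partial_r^2+\Big(\frac{d-1}r-\frac r2\Big)\partial_r-\frac{\mu\cos2\phi}{r^2},$$
which we take in its Friedrichs realization in $L^2(r^{d-1}e^{-r^2/4}dr)$. Positive eigenvalues are unstable modes, and a shift of the blow-up time always produces the eigenvalue $1$.

**Theorem.** *Let $d\ge3$ and $\ell\ge1$. Let $\gamma$ be the smaller root of $\gamma^2-(d-2)\gamma+\mu=0$ if the roots are real, and let $\gamma=\infty$ otherwise.*

1. *(Uniqueness.) For each $k$ there is at most one shrinker with $k$ nodes, up to $\phi\mapsto-\phi$.*
2. *(Existence.) There is one if and only if $1\le k<\gamma/2$.*
3. *(Spectrum.) At this shrinker the eigenvalues of $\mathcal L$ satisfy*
$$\lambda_1>\dots>\lambda_k=1>0>\lambda_{k+1}>\cdots.$$

In the corotational case with $3\le d\le6$ there is therefore exactly one shrinker for each $k\ge1$, and only the first is linearly stable modulo the shift of the blow-up time. The theorem is a special case of Theorem 2.1, which also covers the Yang–Mills flow (Corollary 8.1).

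### Part I: classification of shrinkers

Fan [Fa] constructed infinitely many corotational shrinkers for $3\le d\le6$, and Bizoń and Wasserman [BW] proved that none exist for $d\ge7$. Gastel [Ga] found shrinkers for other maps $\Omega$. Thus the existence statement is essentially known for $\ell=1$, and what it adds is the exact count for all $d$ and $\ell$.

The open questions concerned uniqueness and the spectrum. Biernat and Bizoń [BB] found numerically one shrinker for each $k$, with no eigenvalue in $[0,1)$. Sturm's theorem locates the eigenvalue $1$ in the spectrum, but it does not give this gap. For $d=3$, Biernat and Donninger [BD] used interval arithmetic to construct a monotone shrinker that has the gap. Its nonlinear stability was proved in [BDS], and Angerer, Kistner and Schörkhuber [AKS] recently obtained a stable shrinker in higher dimensions. For the Yang–Mills flow, the stability of Weinkove's explicit shrinker [We] is proved in [DS, GS]. These results concern $k=1$. To our knowledge the gap was not known for any $k\ge2$, and uniqueness was not known even for $k=1$.

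Our proof adapts the scheme by which Badalucco [Ba] extended Tang's uniqueness theorem [Ta] for nodal standing waves from $\mathbb R^n$ to warped products. As in the work of Coffman [Co] and Kwong [Kw], one studies the derivative $v$ of a solution $u$ with respect to the shooting parameter. We take three things from [Ba].

- We follow two Wronskians $M$ and $Q$, of $v$ against $u$ and against a multiplier field applied to $u$. Their Euclidean forms appear in [Ta].
- We seek a cone of values of $(M,Q)$ that survives the oscillations of $u$.
- We use the tail criterion: the sign of $v$ at infinity, checked only at the bound states, determines the whole shooting picture.

Our multiplier field is the generator of the shift of the blow-up time. The linearized operator sends the resulting function to a multiple of itself, and the factor has a fixed sign. As a consequence $(M,Q)$ solves, up to a sign, a *cooperative* linear system wherever a third Wronskian $P$ is positive. The cone is then invariant at every point, whereas in [Ba, Ta] it has to be recovered at each critical point. This requires a sign condition that fails for the equations of [Ba, Ta] (Remark 3.4).

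### Part II: two further uniqueness problems

Bizoń and Chmaj [BC] constructed equivariant harmonic maps $\mathbb S^d\to\mathbb S^d$, $3\le d\le6$, with any number $k\ge1$ of nodes. Corlette and Wald [CW] obtained such sequences for other maps $\Omega$. Theorem 9.1 shows that the number of nodes determines the map.

Forward self-similar solutions of $\partial_\tau\Psi=\Delta\Psi+|\Psi|^{p-1}\Psi$ on $\mathbb R^n$ lead to the equation of Haraux and Weissler [HW]. For subcritical $p$ it has infinitely many rapidly decaying radial solutions [Ws]. Yanagida [Ya] proved uniqueness for each number of nodes when $(n-2)p\le n$. In the rest of the subcritical range, Dohmen and Hirose [DH] proved uniqueness of the positive solution, and the nodal case seems to have remained open. Theorem 10.1 settles it.

### Organization

Section 2 states the general theorem, and Section 3 constructs the cone. Sections 4 and 5 apply it to bound states and determine the spectrum. Section 6 counts nodes for large shooting parameter. Section 7 completes the proof, and Section 8 returns to the two flows. Sections 9 and 10 form Part II.

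# Part I. Classification of shrinkers

## 2. Setting, hypotheses and the classification theorem

We study the equation
$$u''+g(t)u'+f(u)=0,\qquad t\in\mathbb R.\tag{2.1}$$
Throughout, $G$ is a primitive of $g$, and
$$F(s)=\int_0^sf,\qquad q(s)=\frac{f(s)}s,\qquad h(s)=f'(s)-q(s),$$
with $q(0)=f'(0)$. The energy $E=\frac12u'^2+F(u)$ satisfies $E'=-gu'^2$. Our hypotheses are the following.

- **(f1)** $f$ is smooth and odd, and for some $b>0$ we have $f>0$ on $(0,b)$, $f(b)=0$ and $f'(b)<0$.
- **(f2)** $h<0$ on $(0,b)$.
- **(f3)** $F\le F(b)$ on $\mathbb R$.
- **(G)** $g$ is smooth, $g'<0$, $g$ has a zero $t_0$, and $g=\kappa+O(e^{2t})$ as $t\to-\infty$, where $\kappa>0$.

Put $\mu=f'(0)$. Since $sq'(s)=h(s)$, we have $0<q(s)<\mu$ for $0<|s|<b$. Let $\ell$ be the positive root of $\ell^2+\kappa\ell+f'(b)=0$. Let $\gamma$ be the smaller root of $\gamma^2-\kappa\gamma+\mu=0$ if $\kappa^2\ge4\mu$, and let $\gamma=\infty$ otherwise.

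A solution is *regular* if $u=b+O(e^{\ell t})$ as $t\to-\infty$. By Lemma 4.1, the regular solutions form a family $u(\cdot,\alpha)$ indexed by $\alpha=\lim_{t\to-\infty}e^{-\ell t}(b-u)$. A *bound state* is a regular solution with $\alpha>0$ that is defined and bounded on $\mathbb R$. Its nodes are its zeros.

Shrinkers correspond to the damping
$$g(t)=\kappa-\tfrac12e^{2t}.\tag{2.2}$$
In this case we put $r=e^t$. At a bound state, $\mathcal L$ denotes the Friedrichs realization of
$$\partial_r^2+\Big(\frac{\kappa+1}r-\frac r2\Big)\partial_r+\frac{f'(u)}{r^2}\qquad\text{in }L^2(\rho\,dr),\quad\rho=r^{\kappa+1}e^{-r^2/4}.$$

**Theorem 2.1 (Classification).** *Let $f$ satisfy (f1)–(f3), and let $g$ be given by (2.2) with $\kappa>0$. Then:*

1. *every bound state satisfies $|u|<b$ and has finitely many nodes;*
2. *there is exactly one bound state with $k$ nodes if $1\le k<\gamma/2$, and none otherwise;*
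3. *at the bound state with $k$ nodes, $\mathcal L$ has discrete spectrum $\lambda_1>\lambda_2>\cdots$, with $\lambda_k=1$ and $\lambda_{k+1}<0$.*

## 3. The variation equation: identities and an invariant cone

In this section we assume only that $f,g\in C^1(\mathbb R)$ and $f(0)=0$. Let $u$ solve (2.1), put $L=\partial_t^2+g\partial_t+f'(u)$, and let $v$ solve $Lv=0$. Define
$$M=e^G(u'v-uv'),\qquad Q=e^G(u'v'-u''v),\qquad P=e^G(u'^2-uu'').$$

**Lemma 3.1 (Identities).** *We have $Lu=h(u)u$ and $Lu'=-g'u'$, and*
$$M'=e^Gh(u)\,uv,\qquad Q'=e^Gg'\,u'v,\qquad P'=e^G\big(h(u)+g'\big)uu',\tag{3.1}$$
$$Pv=u'M+uQ.\tag{3.2}$$
*Wherever $u\neq0$,*
$$(v/u)'=-e^{-G}M/u^2.\tag{3.3}$$

*Proof.* The first two formulas are (2.1) and its derivative. Then (3.1) follows from
$$\big[e^G(y'z-yz')\big]'=e^G(z\,Ly-y\,Lz),$$
applied to the pairs $(u,v)$, $(v,u')$ and $(u,u')$. Identities (3.2) and (3.3) follow from the definitions. ∎

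A system $X'=a_{11}X+a_{12}Y$, $Y'=a_{21}X+a_{22}Y$ with locally bounded coefficients is *cooperative* if $a_{12},a_{21}\ge0$. If $X$ and $Y$ are both positive at one point, they stay positive. Indeed, up to a first zero of $XY$ we have $X'\ge a_{11}X$ and $Y'\ge a_{22}Y$, so neither function can reach $0$.

**Proposition 3.2 (Invariant cone).** *Let $\sigma\in\{1,-1\}$, and suppose that on $[t_1,t_2]$*
$$\sigma g'\ge0,\qquad\sigma h(u)\ge0,\qquad P>0.\tag{3.4}$$
*If $M>0$ and $\sigma Q>0$ at $t_1$, the same holds on $[t_1,t_2]$.*

*Proof.* Use (3.2) to eliminate $v$ from (3.1):
$$M'=\frac{e^G}P\Big[h(u)\,uu'\,M+\sigma h(u)\,u^2\,(\sigma Q)\Big],\qquad(\sigma Q)'=\frac{e^G}P\Big[\sigma g'\,u'^2\,M+g'\,uu'\,(\sigma Q)\Big].$$
By (3.4) this system is cooperative. ∎

**Lemma 3.3 (The cone on a tail).** *Suppose that on $[t_1,\infty)$ we have (3.4), $M>0$, $\sigma Q>0$ and $\sigma uu'<0$. Then $v$ has at most one zero there, and $M$ and $Q$ do not both tend to $0$ at infinity.*

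*Proof.* By (3.3), $v/u$ is strictly decreasing, which gives the first claim. For large $t$ the functions $\sigma uv$ and $u'v$ therefore have constant and opposite signs. We have
$$M'=e^G\,\sigma h(u)\cdot\sigma uv,\qquad(\sigma Q)'=e^G\,\sigma g'\cdot u'v.$$
Hence one of the positive functions $M$, $\sigma Q$ is eventually nondecreasing. ∎

**Remark 3.4.** We use $\sigma=-1$ in Sections 4–9 and $\sigma=1$ in Section 10. In [Ba, Ta] the damping decreases while $h\ge0$, so (3.4) holds for neither sign.

## 4. Basic properties of regular solutions

Here we assume (f1)–(f3) and (G).

**Lemma 4.1 (Regular solutions).** *For each $\alpha\in\mathbb R$ there is exactly one solution $u(\cdot,\alpha)$ with $e^{-\ell t}(b-u)\to\alpha$ as $t\to-\infty$, and every regular solution is of this form. It is $C^1$ in $\alpha$. The variation $v=\partial_\alpha u$ solves $Lv=0$, and as $t\to-\infty$, locally uniformly in $\alpha$,*
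$$(u-b,\,u')=-e^{\ell t}\big(\alpha+o(1),\ \ell\alpha+o(1)\big),\qquad(v,v')=-e^{\ell t}\big(1+o(1),\ \ell+o(1)\big).\tag{4.1}$$

*Proof.* Put $u=b-e^{\ell t}y$ and $A=e^{G+2\ell t}$. Equation (2.1) becomes
$$(Ay')'=A\,\Phi(t,y),\qquad\Phi(t,y)=e^{-\ell t}f(b-e^{\ell t}y)-\ell(\ell+g)y.$$
By the choice of $\ell$, the function $\Phi$ and its first two $y$-derivatives are $O(e^{\epsilon t})$ for bounded $y$, where $\epsilon=\min(\ell,2)$.

If $y$ is bounded near $-\infty$, then $Ay'$ has a limit there. The limit is $0$, because $1/A$ is not integrable. Hence $y'=O(e^{\epsilon t})$, the function $y$ has a limit $\alpha$, and
$$y(t)=\alpha+\int_{-\infty}^t\frac1{A(s)}\int_{-\infty}^sA(\xi)\,\Phi(\xi,y(\xi))\,d\xi\,ds.\tag{4.2}$$
For $\alpha$ in a bounded set and $t_1$ sufficiently negative, the right side is a uniform contraction on a ball of bounded continuous functions on $(-\infty,t_1]$. This gives existence, uniqueness and $C^1$ dependence. Differentiating (4.2) in $t$ and $\alpha$ gives (4.1). ∎

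For $\alpha>0$ let $(-\infty,T(\alpha))$ be the maximal half-line on which $|u|<b$, and let $N(\alpha)$ be the number of zeros of $u$ in it. These zeros $z_1<z_2<\cdots$ are simple. As in [Ba], a maximal interval on which $uu'<0$ is a *descent*, and one on which $uu'>0$ is an *ascent*.

**Lemma 4.2 (Shape).** *Let $\alpha>0$.*

1. *$T(\alpha)>t_0$. The solution is a bound state if and only if $T(\alpha)=\infty$. Otherwise $u'(T(\alpha))\ne0$.*
2. *$N(\alpha)\ge1$, the interval $(-\infty,z_1)$ is a descent, and there is exactly one critical point $c_i$ between $z_i$ and $z_{i+1}$.*
3. *If $u$ is a bound state with $k<\infty$ nodes, then $(z_k,\infty)$ is an ascent, and $u'$, $u''$ are bounded.*

*Proof.* The energy starts from $F(b)$ and decreases up to $t_0$, so $T=T(\alpha)>t_0$. If $T<\infty$, then $u'(T)\ne0$, because $\pm b$ are equilibria. Beyond $T$ the energy increases, and (f3) gives $\frac12u'^2\ge E(T)-F(b)>0$. So $u$ is not a bound state. This proves (1).

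At a critical point before $T$ we have $uu''=-uf(u)<0$, so $|u|$ has a strict local maximum. Since $u'<0$ near $-\infty$, this gives (2), except for the existence of $z_1$ when $T=\infty$.

Let $T=\infty$. As $e^G$ is integrable at $+\infty$, the function $e^Gu'$ has a limit. The limit is $0$, since $u$ is bounded. Thus
$$e^{G(t)}u'(t)=\int_t^\infty e^Gf(u).\tag{4.3}$$
It follows that $uu'>0$ on every half-line $(t,\infty)$ free of zeros. In particular $u$ has a zero. For $s>t>t_0$ we have $G(s)-G(t)\le g(t)(s-t)$, so (4.3) gives $|u'(t)|\le C/|g(t)|$. Hence $u'$ and $u''=-gu'-f(u)$ are bounded. ∎

**Proposition 4.3 (Signs of the Wronskians).** *For every $\alpha>0$,*
$$P>0,\qquad M>0,\qquad Q<0\tag{4.4}$$
*on $(-\infty,z_1]$. At a bound state with finitely many nodes, (4.4) holds on $\mathbb R$.*

*Proof.* By (4.1), the three functions tend to $0$ at $-\infty$. Since $h(u)+g'<0$, the function $P$ is strictly increasing on descents and strictly decreasing on ascents. In particular $P>0$ on $(-\infty,z_1]$.

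At a bound state we also have $P(c_i)=e^Guf(u)>0$, and $P\to0$ at $+\infty$ by Lemma 4.2(3). So each descent starts, and each ascent ends, with $P\ge0$. Therefore $P>0$ on $\mathbb R$.

Near $-\infty$ we have $0<u<b$, $u'<0$ and $v<0$. By (3.1), $M'>0>Q'$ there, and hence $M>0>Q$. Proposition 3.2 with $\sigma=-1$ propagates these signs. ∎

## 5. The tail sign and the spectrum

In Sections 5–7 the damping is (2.2). Put $\Lambda=\max_{[-b,b]}|f'|$, and fix $T_*$ with $g(T_*)\le-\Lambda-2$.

**Lemma 5.1 (Escape).** *Let $y''+gy'+Vy=0$ on $[t_1,t_2)$, where $t_1\ge T_*$ and $|V|\le\Lambda$. If $y'(t_1)>y(t_1)\ge0$, then $y'>y>0$ on $(t_1,t_2)$.*

*Proof.* As long as $y'>y$, the function $y$ is positive. At a first point with $y'=y$ we would have $(y'-y)'=(-g-V-1)y>0$, which is impossible. ∎

Apply the lemma to $y=\pm u$, with $V=q(u)$. It shows that $u$ has at most one zero in $[T_*,T(\alpha))$. Hence $N(\alpha)<\infty$, which together with Lemma 4.2 proves Theorem 2.1(1).

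Since $f$ is odd, we may replace $(u,v)$ by $(-u,-v)$, and this leaves $M,Q,P$ unchanged. When we study the tail of a bound state, we use this freedom to make $u$ positive there.

**Proposition 5.2 (Tail sign).** *Let $u$ be a bound state with $k$ nodes, positive on its tail. Then:*

1. *$v'<v<0$ for all large $t$;*
2. *$v\notin L^2(\rho\,dr)$;*
3. *$v$ has exactly $k$ zeros, one on each ascent.*

*Proof.* (1) By Lemma 4.2(3) and Proposition 4.3, Lemma 3.3 applies with $\sigma=-1$. So $v\ne0$ for large $t$.

Suppose that $v'/v\le1$ for all large $t$. Then $v=O(e^t)$, so $e^Gv\to0$ and $(e^Gv')'=-e^Gf'(u)v$ is integrable at infinity. The limit of $e^Gv'$ is $0$, for otherwise $v$ would grow faster than $e^t$. Since $u,u',u''$ are bounded, $M$ and $Q$ both tend to $0$. This contradicts Lemma 3.3.

Hence $v'/v>1$ at arbitrarily large times. By Lemma 5.1 the inequality persists, and $|v|\to\infty$. As $v/u$ is decreasing and $0<u<b$, the sign of $v$ is negative.

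(2) By (1) and (3.1), $M$ is eventually increasing. Then (3.3) gives $-(v/u)'\ge ce^{-G}$ for large $t$, with $c>0$. Both $u$ and $|g|$ are eventually increasing, so integration gives $|v|\ge c'e^{-G}/|g|$ for large $t$. Since $\rho\,dr$ is a constant multiple of $e^{G+2t}dt$, the claim follows.

(3) At a zero of $v$, (4.4) reads $uv'<0$ and $u'v'<0$, so the zero lies on an ascent. On an ascent, $v/u$ is strictly decreasing. It tends to $+\infty$ at the left end $z_i$, where $M=e^Gu'v>0$. It is negative at a finite right end $c_i$, where $Q=e^Gf(u)v<0$. On the last ascent it is eventually negative by (1). There are $k$ ascents, and each contains exactly one zero. ∎

*Proof of Theorem 2.1(3).* Conjugation by $\rho^{1/2}$ turns $-\mathcal L$ into
$$-\partial_r^2+\frac{\kappa^2-1-4f'(u)}{4r^2}+\frac{r^2}{16}-\frac{\kappa+2}4.$$
Near $r=0$ we have $f'(u)<0$. By Hardy's inequality and the growth of the potential, this operator is bounded below and has discrete spectrum. It is in the limit point case at infinity.

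We use the classical oscillation theorem for such operators ([Wd, §14], with [NZ] for the Friedrichs condition). Let $y_\lambda$ be a nontrivial solution of $\mathcal Ly=\lambda y$ that is principal at $0$, meaning $\int_0dr/(\rho y_\lambda^2)=\infty$. The theorem says that:

- $\lambda$ is an eigenvalue exactly when $y_\lambda\in L^2(\rho\,dr)$, and all eigenvalues are simple;
- the number of eigenvalues greater than $\lambda$ equals the number of zeros of $y_\lambda$ in $(0,\infty)$.

As differential expressions $\mathcal L=e^{-2t}L$, and $g'=-e^{2t}$. Therefore $\mathcal Lv=0$ and $\mathcal Lu'=u'$. Both functions are principal at $0$ by (4.1). By Proposition 5.2, there are exactly $k$ positive eigenvalues, and $0$ is not an eigenvalue. The function $u'$ is bounded and has the $k-1$ zeros $c_1,\dots,c_{k-1}$. Hence $\lambda_k=1$. ∎

## 6. The scaled limit and the number of nodes

The linearization of (2.1) at $u=0$ is
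$$Z''+gZ'+\mu Z=0.\tag{6.1}$$
Put $\nu=\lceil\gamma/2\rceil$, with $\nu=\infty$ if $\gamma=\infty$.

If $\gamma=\infty$, every solution of (6.1) has infinitely many zeros. Indeed, $y=e^{G/2}Z$ solves $y''+(\mu-g^2/4-g'/2)y=0$, and the coefficient tends to $\mu-\kappa^2/4>0$ at $-\infty$.

If $\gamma<\infty$, the substitution $Z=r^{-\gamma}Y(x)$, $x=r^2/4$, gives Kummer's equation
$$xY_{xx}+\big(1+\tfrac\kappa2-\gamma-x\big)Y_x+\tfrac\gamma2Y=0.$$
In this case we fix the solution
$$Z=r^{-\gamma}\,{}_1F_1\big(-\tfrac\gamma2;\,1+\tfrac\kappa2-\gamma;\,\tfrac{r^2}4\big).$$
For $a<0<c$, the function ${}_1F_1(a;c;\cdot)$ has exactly $\lceil-a\rceil$ positive zeros [DL, §13.9(i)]. Since $0<\gamma\le\kappa/2$, the solution $Z$ has exactly $\nu$ zeros.

**Lemma 6.1 (Upper bound).** *A bound state has fewer than $\nu$ nodes.*

*Proof.* We may assume $\gamma<\infty$. If $u$ has $k$ nodes, it suffices to find a zero of $Z$ in each of the $k+1$ components $(z,z')$ of $\{u\ne0\}$.

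Suppose one component contains none, and change signs so that $u,Z>0$ on it. Then $W=e^G(u'Z-uZ')$ satisfies
$$W'=e^G\big(\mu-q(u)\big)uZ>0.$$
If $z$ is finite, $W(z)\ge0$. If $z=-\infty$, then $W=O(e^{(\kappa-\gamma)t})\to0$ there. So $W$ is positive and increasing on $(z,z')$.

A finite $z'$ would give $W(z')\le0$, so $z'=\infty$. But then $(Z/u)'=-e^{-G}W/u^2\to-\infty$, which contradicts $Z>0$. ∎

**Lemma 6.2 (Lower bound).** *$\sup_{\alpha>0}N(\alpha)\ge\nu$.*

*Proof.* *Step 1: $u(\cdot,\alpha)\to0$ locally uniformly as $\alpha\to\infty$.* The translate $u(t-\ell^{-1}\log\alpha,\alpha)$ is the regular solution with parameter $1$ for the damping $\kappa-\frac12\alpha^{-2/\ell}e^{2t}$. By (4.2) and continuous dependence, it converges in $C^1_{\rm loc}$ to the regular solution $u_*$ with parameter $1$ and constant damping $\kappa$.

The energy of $u_*$ decreases strictly from $F(b)$, and $0$ is the only equilibrium in $(-b,b)$. By LaSalle's principle, $(u_*,u_*')\to(0,0)$ at $+\infty$. Hence, given $\delta>0$, for large $\alpha$ the energy of $u(\cdot,\alpha)$ is less than $\delta$ at a time that tends to $-\infty$. It stays below $\delta$ up to $t_0$. On $[t_0,T(\alpha))$ we have $F(u)\ge0$, so $E'\le2|g|E$. Since $\delta$ is arbitrary, $T(\alpha)\to\infty$ and $E\to0$ locally uniformly. This proves the claim.

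*Step 2: for each integer $j\le\nu$, some nontrivial solution of (6.1) has at least $j+1$ zeros.* This is clear if $\gamma=\infty$. Otherwise choose $t_1$ with $Z>0$ on $(-\infty,t_1]$. For $s<t_1$ let $Z_s$ be the solution given on that half-line by
$$Z_s(t)=Z(t)\,\frac{I_s(t)}{I_s(t_1)},\qquad I_s(t)=\int_s^te^{-G}Z^{-2}.$$
Since $2\gamma\le\kappa$, we have $I_s(t_1)\to\infty$ as $s\to-\infty$. So the Cauchy data of $Z_s$ at $t_1$ converge to those of $Z$. For very negative $s$, the function $Z_s$ has $\nu$ zeros near those of $Z$, and one more at $s$.

*Step 3: conclusion.* Take a compact interval with these $j+1$ zeros in its interior. On it $q(u(\cdot,\alpha))\to\mu$ uniformly. So for large $\alpha$ the equation $y''+gy'+q(u)y=0$ has a nontrivial solution with at least $j+1$ zeros there. The function $u$ solves the same equation, and Sturm's separation theorem gives $N(\alpha)\ge j$. ∎

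## 7. Jumps and the proof of the classification theorem

The next lemma is the counting argument behind the tail criterion of [Ba, §19].

**Lemma 7.1 (Staircase).** *Let $N:(0,\infty)\to\mathbb Z$ and $B\subset(0,\infty)$ satisfy the following.*

- *(a) $N$ is constant near each point outside $B$.*
- *(b) Near each $\hat\alpha\in B$, we have $N(\alpha)=N(\hat\alpha)$ for $\alpha<\hat\alpha$ and $N(\alpha)=N(\hat\alpha)+1$ for $\alpha>\hat\alpha$.*
- *(c) $N=k_0$ near $0$.*

*Then $N$ maps $B$ bijectively onto $\{k\in\mathbb Z:k_0\le k<\sup N\}$.*

*Proof.* By (a) and (b), $B$ is the set of discontinuities of $N$, and every point has a punctured neighborhood on which $N$ is locally constant. With (c), this shows that $B\cap(0,R]$ is finite for every $R$. Therefore $N(\alpha)=k_0+\#\big(B\cap(0,\alpha)\big)$, and the claim follows. ∎

*Proof of Theorem 2.1(2).* Let $B$ be the set of parameters of bound states. We check (a)–(c) with $k_0=1$.

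(a) If $\alpha\notin B$, the solution leaves $(-b,b)$ transversally at a finite time, and its earlier zeros are simple. By (4.1), no zero can enter from $-\infty$. So $N$ is constant near $\alpha$.

(b) Let $\hat u=u(\cdot,\hat\alpha)$ be a bound state with $k$ nodes. Multiply all solutions by $(-1)^k$, so that $\hat u$ is positive on its tail. By Proposition 5.2 there is $t_1>\max(T_*,z_k)$ with $v'(t_1)<v(t_1)<0$.

For $\alpha\ne\hat\alpha$ close to $\hat\alpha$, we have $T(\alpha)>t_1$, and $u=u(\cdot,\alpha)$ has exactly $k$ zeros before $t_1$ and is positive at $t_1$. Moreover,
$$y=\frac{\hat u-u}{\alpha-\hat\alpha}$$
satisfies $y'(t_1)>y(t_1)>0$. By the mean value theorem, Lemma 5.1 applies to $y$ on $[t_1,T(\alpha))$. So $y$ is positive and grows at least exponentially, which forces $T(\alpha)<\infty$.

If $\alpha<\hat\alpha$, then $u>\hat u>0$ on this interval, and $N(\alpha)=k$. If $\alpha>\hat\alpha$, then $u<\hat u<b$, so $u$ exits through $-b$. It therefore has a zero after $t_1$, and only one by Lemma 5.1. Hence $N(\alpha)=k+1$.

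(c) As $\alpha\to0$, we have $u(\cdot,\alpha)\to b$ uniformly on $(-\infty,T_*]$. So $N(\alpha)\le1$ for small $\alpha$, and $N(\alpha)=1$ by Lemma 4.2(2).

By Lemma 7.1, each $k$ with $1\le k<\sup N$ is the number of nodes of exactly one bound state, and there are no other bound states. Lemmas 6.1 and 6.2 identify this range with $1\le k<\nu$. For an integer $k$, this is the condition $1\le k<\gamma/2$. ∎

## 8. Shrinkers of the two flows

*Proof of the theorem of the introduction.* With $t=\log r$ and $u=\frac\pi2-\phi$, equation (1.1) becomes (2.1)–(2.2) with
$$\kappa=d-2,\qquad f(u)=\tfrac\mu2\sin2u,\qquad b=\tfrac\pi2.$$
Condition (f1) is clear. Condition (f2) is the inequality $x\cos x<\sin x$ on $(0,\pi)$, and (f3) holds since $F(u)=\frac\mu2\sin^2u$. The numbers $\ell,\mu,\gamma$ and the operator $\mathcal L$ agree with those of Section 1.

A shrinker is a bounded regular solution with $\alpha\ne0$, and $\phi\mapsto-\phi$ reverses the sign of $\alpha$. For $\alpha>0$ we have $|u|<\frac\pi2$, so the nodes of $\phi$ are the zeros of $u$. Theorem 2.1 now gives all three claims. ∎

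For example, when $\ell=2$ there are infinitely many shrinkers for $3\le d\le11$. For $d\ge12$ we have $2<\gamma\le4$, so there is exactly one up to sign.

For $SO(d)$-equivariant connections on $\mathbb R^d$, the shrinkers of the Yang–Mills flow are the nonconstant bounded solutions of
$$u_{rr}+\Big(\frac{d-3}r-\frac r2\Big)u_r+\frac{d-2}{r^2}\,u(1-u^2)=0,\qquad u=1+O(r^2)\ \text{ at }0\tag{8.1}$$
(see [Ga, We] for the reduction).

**Corollary 8.1 (Yang–Mills shrinkers).** *For $5\le d\le9$, problem (8.1) has exactly one nonconstant bounded solution with $k$ zeros for each $k\ge1$, and no others. Its linearization satisfies $\lambda_k=1$ and $\lambda_{k+1}<0$. For $d\ge10$ there is no nonconstant bounded solution.*

*Proof.* Here $\kappa=d-4$, $f(u)=(d-2)u(1-u^2)$, $b=1$, $\ell=2$ and $\mu=d-2$, and (f1)–(f3) hold. If $\alpha<0$, then $u>1$ and $e^Gu'$ is positive and increasing, so $u$ is unbounded. Thus Theorem 2.1 describes all nonconstant bounded solutions.

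For $d\ge5$, we have $\kappa^2<4\mu$ exactly when $d\le9$. For $d\ge10$ the polynomial $s^2-\kappa s+\mu$ takes the value $10-d\le0$ at $s=2$, so $\gamma\le2$. ∎

# Part II. Two further uniqueness problems

## 9. Harmonic maps between spheres

Let $d\ge3$, and let $\Omega,\ell,\mu$ be as in Section 1. Consider the smooth maps $\mathbb S^d\to\mathbb S^m$ of the form
$$(x\sin\psi,\ \cos\psi)\longmapsto\big(\Omega(x)\sin\phi(\psi),\ \cos\phi(\psi)\big),\qquad x\in\mathbb S^{d-1},\quad\phi(0)=0.\tag{9.1}$$
Put $t=\log\tan(\psi/2)$ and $u=\frac\pi2-\phi$. The harmonic map equation is then (2.1) with
$$f(u)=\tfrac\mu2\sin2u,\qquad g=-(d-2)\tanh t.$$
This damping satisfies (G), so Section 4 applies.

**Theorem 9.1 (Uniqueness on spheres).** *For each $k$ there is at most one nonconstant harmonic map (9.1) with $k$ nodes, up to $\phi\mapsto-\phi$. Normalized by $\alpha>0$, it satisfies $u(-t)=(-1)^ku(t)$.*

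In particular, for $\Omega=\mathrm{id}$ and $3\le d\le6$ the maps of [BC] are the only ones. The proof uses a finite-difference form of Proposition 3.2. Comparing two orbits in polar coordinates in this way is in the spirit of the Prüfer arguments of Yanagida [Ya2].

*Proof.* We may assume $\alpha>0$. By smoothness at the two poles and Lemma 4.2, $u$ is a bound state with $u=(-1)^kb+O(e^{-\ell t})$ at $+\infty$. Since $g$ and $f$ are odd, $\tilde u(t)=(-1)^ku(-t)$ is a solution of the same kind. So the symmetry follows from uniqueness.

*Step 1: the first zero.* For every $\alpha>0$, Proposition 4.3 gives, at $z_1=z_1(\alpha)$,
$$\frac{dz_1}{d\alpha}=-\frac v{u'}<0,\qquad\frac d{d\alpha}\,\frac{u'(z_1)^2}2=u'v'-u''v=e^{-G}Q<0.$$
Thus, of two regular solutions with positive parameters, the one whose first zero comes later crosses it at greater speed.

*Step 2: propagation.* Let $u_1,u_2$ be bound states with $k$ nodes and parameters $\alpha_1<\alpha_2$. Write
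$$(u_i,u_i')=R_i(\cos\theta_i,-\sin\theta_i),\qquad\theta_i(-\infty)=0.$$
By Proposition 4.3, $\Theta_i:=\theta_i'=e^{-G}P_i/R_i^2>0$. So the times $t_i$ and the radii $R_i$ are functions of a common angle $\theta\in[\frac\pi2,k\pi-\frac\pi2]$.

Put $c=\cos\theta$, $s=\sin\theta$ and $\beta_i=c\,q(R_ic)-s\,g(t_i)$. Equation (2.1) gives
$$\Theta_i=s^2+c\beta_i,\qquad\frac{d\log R_i}{d\theta}=\frac{s(\beta_i-c)}{\Theta_i}.$$
Hence $X=t_1-t_2$ and $Y=\log(R_1/R_2)$ satisfy
$$\frac{dX}{d\theta}=\frac{c\,(\beta_2-\beta_1)}{\Theta_1\Theta_2},\qquad\frac{dY}{d\theta}=-\frac{s\,(\beta_2-\beta_1)}{\Theta_1\Theta_2}.$$
The derivative of $q(Rc)$ with respect to $\log R$ is $h(Rc)\le0$, and $g'<0$. By the mean value theorem,
$$\beta_2-\beta_1=c\,A_1Y-s\,A_2X$$
with bounded $A_1,A_2\ge0$. So the system for $(X,Y)$ is cooperative. By Step 1, $X,Y>0$ at $\theta=\frac\pi2$, and therefore also at $\theta=k\pi-\frac\pi2$.

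*Step 3: reflection.* By Step 2, the last zero of $u_1$ comes later than that of $u_2$, and is crossed at greater speed. So the first zero of $\tilde u_1$ comes earlier than that of $\tilde u_2$, and is crossed at greater speed. This contradicts Step 1. ∎

## 10. The Haraux–Weissler equation

Put $a=\frac2{p-1}$. The function $\tau^{-a/2}w(|x|/\sqrt\tau)$ solves the semilinear heat equation on $\mathbb R^n$ when
$$w_{rr}+\Big(\frac{n-1}r+\frac r2\Big)w_r+\frac a2w+|w|^{p-1}w=0,\qquad w(0)=\alpha,\quad w_r(0)=0.\tag{10.1}$$
The solution $w$ is *rapidly decaying* if $r^aw\to0$ as $r\to\infty$.

**Theorem 10.1 (Rapidly decaying solutions).** *Let $n\ge3$ and $\frac n{n-2}<p<\frac{n+2}{n-2}$. For every $k\ge0$ there is exactly one $\alpha>0$ for which $w$ is rapidly decaying and has $k$ zeros.*

*Proof.* With $t=\log r$, the function $u=r^aw$ solves (2.1) with
$$g=n-2-2a+\tfrac12e^{2t},\qquad f(u)=|u|^{p-1}u-\omega u,\qquad\omega=a(n-2-a).$$
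The range of $p$ says that $\omega>0$ and that $g$ has a zero $t_0$. Now $g'>0$ and $h(u)=(p-1)|u|^{p-1}\ge0$, so we take $\sigma=1$. The energy increases strictly from $0$ up to $t_0$, and decreases strictly afterwards. Let $v=\partial_\alpha u$, and let $N(\alpha)$ be the number of zeros of $u$ in $\mathbb R$.

*Step 1: limits at infinity.* Let $\alpha$ range over a compact subset of $(0,\infty)$. Since $E\le E(t_0)$, the solutions are global and uniformly bounded, so $|q(u)|,|f'(u)|\le\Lambda$ for some $\Lambda$. Fix $T_1$ with $g(T_1)\ge\Lambda+1$. On $[T_1,\infty)$ the function $e^{-t}$ is a positive supersolution of $y''+gy'+q(u)y=0$. By Sturm comparison, $u$ has at most one zero there, and $N(\alpha)<\infty$.

Let $y$ be $u$ or $v$. Since $g$ is increasing, for $T_1\le s\le t$ we have
$$|y'(t)|\le e^{-g(s)(t-s)}|y'(s)|+\Lambda\int_s^te^{-g(\xi)(t-\xi)}|y(\xi)|\,d\xi,$$
and hence
$$\int_s^t|y'|\le\frac{|y'(s)|}{g(s)}+\Lambda\int_s^t\frac{|y|}g.$$
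The function $1/g$ is integrable at infinity. So the second inequality with $s=T_1$ and Gronwall's lemma bound $y$ uniformly, and the first inequality then bounds $y'$. Letting $s\to\infty$ in the second, we see that $y$ converges at infinity, uniformly in $\alpha$. Therefore $u_\infty(\alpha)=\lim_{t\to\infty}u(t,\alpha)$ is $C^1$, with $u_\infty'(\alpha)=v(\infty)$. Put $B=\{\alpha>0:u_\infty(\alpha)=0\}$.

*Step 2: decay.* Suppose that $y''+gy'+Vy=0$ near $+\infty$, with $V<0$, $y>0$ and $y\to0$. Then $e^Gy'$ is increasing. It must stay negative, so it is bounded. Consequently
$$y,\ y'=O(e^{-G}).\tag{10.2}$$
For $\alpha\in B$ this applies to $\pm u$, because $q(u)\to-\omega$. It follows that $u''=O(ge^{-G})$, and that $P\to0$ at $+\infty$.

*Step 3: the cone.* Let $\alpha\in B$. Then $\lim_{t\to\infty}E\ge0$, so $E>0$ on $\mathbb R$. At a critical point we thus have $F(u)>0$, hence $uf(u)>0$, and $|u|$ has a strict local maximum. So each component of $\{u\ne0\}$ consists of one ascent followed by one descent.

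At $-\infty$ the functions $u,u',u'',v,v'$ are $O(e^{at})$. Hence $P,M,Q=O(e^{(n-2)t})\to0$ there. By (3.1), $P$ increases strictly on ascents and decreases strictly on descents. It is positive at the zeros of $u$ and tends to $0$ at $\pm\infty$. Therefore $P>0$ on $\mathbb R$.

Near $-\infty$ we have $u,u',v>0$, so $M,Q>0$ there by (3.1). Proposition 3.2 gives $M,Q>0$ on $\mathbb R$.

*Step 4: the tail sign.* Normalize $u>0$ on the tail, where $uu'<0$. By Lemma 3.3, $v$ eventually has one sign. Suppose $v(\infty)=0$. Since $f'(u)\to-\omega$, (10.2) applies to $\pm v$, and $M,Q=O(ge^{-G})\to0$. This contradicts Lemma 3.3. So $v(\infty)\ne0$. As $v/u$ decreases and $u\downarrow0$, we conclude that $v(\infty)<0$.

*Step 5: the staircase.* We apply Lemma 7.1 with $k_0=0$. Condition (a) follows from the uniform convergence in Step 1 and the simplicity of the zeros of $w$.

For (b), let $\hat\alpha\in B$ have $k$ zeros, keep the normalization of Step 4, and take $T_1$ beyond the last zero. Nearby solutions have $k$ zeros before $T_1$, are positive at $T_1$, and have at most one zero afterwards. Since $u_\infty'(\hat\alpha)<0$, their limit is positive for $\alpha<\hat\alpha$ and negative for $\alpha>\hat\alpha$. So $N=k$ in the first case and $N=k+1$ in the second.

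For (c), note that $\frac12w_r^2+\frac a4w^2+\frac1{p+1}|w|^{p+1}$ is nonincreasing, so $|w|\le\alpha$. The positive function $e^{-r^2/4}$ solves
$$y_{rr}+\Big(\frac{n-1}r+\frac r2\Big)y_r+\frac n2y=0.$$
By Sturm comparison, $w$ has no zero when $\frac a2+\alpha^{p-1}<\frac n2$. This holds for small $\alpha$, since $a<n-2$.

Finally, as $\alpha\to\infty$, the functions $\alpha^{-1}w(\alpha^{-1/a}r)$ converge locally uniformly to the radial solution of $\Delta W+|W|^{p-1}W=0$ with $W(0)=1$. For $1<p<\frac{n+2}{n-2}$ this solution has infinitely many simple zeros, a classical fact proved for instance in [Ba, §5]. Hence $\sup N=\infty$, and Lemma 7.1 completes the proof. ∎

## References

[AKS] J. Angerer, S. Kistner, B. Schörkhuber, *Existence of a stable shrinker for the corotational harmonic map heat flow in higher space dimensions*, arXiv:2607.27072.

[Ba] V. Badalucco, *Existence and uniqueness of radial bound states with prescribed number of nodes for nonlinear dispersive equations on spherically symmetric manifolds*, arXiv:2610.13813.

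[BB] P. Biernat, P. Bizoń, *Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres*, Nonlinearity 24 (2011).

[BC] P. Bizoń, T. Chmaj, *Harmonic maps between spheres*, Proc. Roy. Soc. London Ser. A 453 (1997).

[BD] P. Biernat, R. Donninger, *Construction of a spectrally stable self-similar blowup solution to the supercritical corotational harmonic map heat flow*, Nonlinearity 31 (2018).

[BDS] P. Biernat, R. Donninger, B. Schörkhuber, *Stable self-similar blowup in the supercritical heat flow of harmonic maps*, Calc. Var. Partial Differential Equations 56 (2017).

[BW] P. Bizoń, A. Wasserman, *Nonexistence of shrinkers for the harmonic map flow in higher dimensions*, Int. Math. Res. Not. (2015).

[Co] C. V. Coffman, *Uniqueness of the ground state solution for $\Delta u-u+u^3=0$ and a variational characterization of other solutions*, Arch. Rational Mech. Anal. 46 (1972).

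[CW] K. Corlette, R. M. Wald, *Morse theory and infinite families of harmonic maps between spheres*, Comm. Math. Phys. 215 (2001).

[DH] C. Dohmen, M. Hirose, *Structure of positive radial solutions to the Haraux–Weissler equation*, Nonlinear Anal. 33 (1998).

[DL] *NIST Digital Library of Mathematical Functions*, Chapter 13.

[DS] R. Donninger, B. Schörkhuber, *Stable blowup for the supercritical Yang–Mills heat flow*, J. Differential Geom. 113 (2019).

[Fa] H. Fan, *Existence of the self-similar solutions in the heat flow of harmonic maps*, Sci. China Ser. A 42 (1999).

[Ga] A. Gastel, *Singularities of first kind in the harmonic map and Yang–Mills heat flows*, Math. Z. 242 (2002).

[GS] I. Glogić, B. Schörkhuber, *Nonlinear stability of homothetically shrinking Yang–Mills solitons in the equivariant case*, Comm. Partial Differential Equations 45 (2020).

[HW] A. Haraux, F. B. Weissler, *Non-uniqueness for a semilinear initial value problem*, Indiana Univ. Math. J. 31 (1982).

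[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[NZ] H.-D. Niessen, A. Zettl, *Singular Sturm–Liouville problems: the Friedrichs extension and comparison of eigenvalues*, Proc. London Math. Soc. 64 (1992).

[Ta] M. Tang, *Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\mathbb R^n$, $n\ge3$*, arXiv:2409.06915.

[Wd] J. Weidmann, *Spectral Theory of Ordinary Differential Operators*, Lecture Notes in Math. 1258, Springer, 1987.

[We] B. Weinkove, *Singularity formation in the Yang–Mills flow*, Calc. Var. Partial Differential Equations 19 (2004).

[Ws] F. B. Weissler, *Rapidly decaying solutions of an ordinary differential equation with applications to semilinear elliptic and parabolic partial differential equations*, Arch. Rational Mech. Anal. 91 (1986).

[Ya] E. Yanagida, *Uniqueness of rapidly decaying solutions to the Haraux–Weissler equation*, J. Differential Equations 127 (1996).

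[Ya2] E. Yanagida, *Structure of radial solutions to $\Delta u+K(|x|)|u|^{p-1}u=0$ in $\mathbb R^n$*, SIAM J. Math. Anal. 27 (1996).
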